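\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\arabic{para}}
\newcommand{\pa}{\medskip\refstepcounter{para}\noindent{\bf[\thepara]} }
\newcommand{\pr}[1]{{\bf[\ref{#1}]}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\LB}{\mathrm{LB}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title{Finite gauge groups, flux metamorphosis and finiteness of loop braiding in (3+1)-dimensional topological phases}
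\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We prove that every state of a three-dimensional spin lattice which satisfies the two local entropy axioms of the entanglement bootstrap has a finite gauge group $G$. No Hamiltonian, field theory or category of excitations is assumed. The fluxes through a handlebody of genus $k$ are the conjugacy classes of $k$-tuples in $G$, and the topological entanglement entropy of a solid torus is $\log|G|$. We deduce that the motion group of any link acts on the excitations supported on that link through a virtually abelian group, and that the loop braid group acts through a finite group. So in no such phase is the braiding of loops universal for quantum computation.

\section{Introduction}

This work concerns the question of which statistics the loop-like excitations of a (3+1)-dimensional topological phase can have. Motions of $n$ unknotted and unlinked loops form the loop braid group $\LB_n$ \cite{BWC,Dam}. In gauge theory with a finite group $G$, loops carry fluxes in $G$. Passing one loop through another causes Bais' flux metamorphosis \cite{Bais}:
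\begin{equation}\label{bais}
(g,h)\longmapsto (h,\,h^{-1}gh).
\end{equation}
Bullivant, Faria Martins and Martin \cite{BFM} proposed a version of \eqref{bais} for finite 2-groups, and obtained unitary representations of $\LB_n$ from it. One would like to know how far such generalisations can go. In particular, can loops braid as richly as non-abelian anyons in the plane \cite{KMRW,RW}? Algebra does not forbid it: the pure subgroup of $\LB_2$ is free of rank two, so it has dense unitary representations in every dimension.

We answer these questions for a class of phases defined by a local condition on the ground state alone.

\pa\label{lattice}
Let $u_0,\dots,u_3\in\R^3$ be unit vectors pointing to the vertices of a regular tetrahedron. They generate the body-centred cubic lattice $\Lambda$, whose points we call {\em sites}. A site $v$ has fourteen {\em neighbours} $v+u_S$, where $u_S=\sum_{i\in S}u_i$ and $S$ is a proper non-empty subset of $\{0,1,2,3\}$. These correspond to the facets of the Voronoi cell of $v$. The facets of $S$ and $T$ meet when $S\subset T$ or $T\subset S$. The {\em star} $\st(v)$ consists of $v$ and its neighbours. A partition of the neighbours into sets $B$ and $D$ is {\em admissible} if each of the two corresponding unions of facets is connected or empty.

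Each site carries a finite dimensional Hilbert space. A state $\sigma$ of the lattice is a compatible family of density matrices $\sigma_A$, for $A\subset\Lambda$ finite. We write $S(A)$ for the von Neumann entropy, $AB$ for a union, and $S(A|B)=S(AB)-S(B)$.

\begin{Definition}[Liquid state]\label{liquid}
The state $\sigma$ is {\em liquid} if, for each site $v$ and each admissible partition $(B,D)$ of its neighbours:
\begin{equation}\label{axiom}
S(v|B)+S(v|D)=0.
\end{equation}
\end{Definition}

These are the axioms of the entanglement bootstrap of Shi, Kato and Kim \cite{SKK}, taken to three dimensions by Huang, McGreevy and Shi \cite{HMS}. The case $D=\emptyset$ is their A0, and the other cases are their A1. A site should be thought of as a block of many microscopic spins. The axioms express a strict area law. They hold for the ground state of finite group gauge theory \cite{HMS}. In the plane, their analogues allow anyons with universal braiding. We do not assume translation invariance. From now on $\sigma$ is a fixed liquid state.

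\pa
A {\em region} is a compact 3-manifold $M$ immersed in $\R^3$, magnified until it is very large compared with the lattice spacing. Its {\em information convex set} $\Sigma(M)$ consists of the states on $M$ which look locally like $\sigma$; see Def.~\ref{defSigma}. This is the state space of a finite dimensional $C^*$-algebra:
$$\A(M)=\bigoplus_i \mathrm{End}(V_i).$$
States can be restricted to subregions. They can also be {\em transported}, by local operations, when $M$ is deformed.

Let $M_L$ be the exterior of a link $L$ in a large ball. Then $\Sigma(M_L)$ describes all excitations supported on $L$, and the $V_i$ are their fusion spaces. By transport, the motion group of $L$ acts on $\Sigma(M_L)$. This action is what we mean by the statistics of these excitations. The stabiliser of the summand $i$ acts projectively on $V_i$.

\pa
For a finite group $G$ and a connected region $M$, put $\Fl(M)=\Hom(\pi_1M,G)/G$, the set of {\em fluxes}. For $P\in\Fl(M)$, let $|P|$ be the number of homomorphisms in the conjugacy class $P$. Our results are the following.

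\begin{Theorem}[The gauge group]\label{thA}
There is a finite group $G$, unique up to isomorphism, with the following properties.
\begin{enumerate}
\item[(a)] For each connected region $M$ there are non-zero orthogonal projections $E_P\in\A(M)$, $P\in\Fl(M)$, with sum $1$. The resulting probability distribution of flux is preserved by transport. Restriction to a connected subregion $M'$ pushes it forward along $\Fl(M)\to\Fl(M')$.
\item[(b)] If $M$ is a handlebody, then the $E_P$ span $\A(M)$. The unique state $\rho_P$ of flux $P$ satisfies $S(\rho_P)-S(\rho_1)=\log|P|$, where $1$ is the trivial flux.
\item[(c)] Let $T\subset\R^3$ be a solid torus, covered by balls $T_1,T_2$ which overlap in a thickening $T_0$ of two meridian discs. Then, in the state $\sigma$:
$$S(T_1)+S(T_2)-S(T_0)-S(T)=\log|G|.$$
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Motions of links]\label{thB}
Let $L$ be any link. A motion of $L$ ending at the diffeomorphism $\phi$ sends states of flux $P$ to states of flux $P\circ\phi_*^{-1}$. The motion group of $L$ acts on $\Sigma(M_L)$ through a virtually abelian group.
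\end{Theorem}

\begin{Theorem}[Loop braiding is finite]\label{thC}
If $L$ is the $n$-component unlink, then $\LB_n$ acts on $\Sigma(M_L)$ through a finite group.
\end{Theorem}

For the unlink, the first statement of Thm.~\ref{thB} is \eqref{bais}. So flux metamorphosis is governed by an ordinary finite group in every liquid state, whatever the model from which the state came.

\pa
Let us compare with earlier work. Lan, Kong and Wen \cite{LKW,LW} argued that (3+1)-dimensional topological orders are finite gauge theories, and Johnson-Freyd \cite{JF} gave a mathematical treatment; see \cite{ZLW} for the place of higher gauge theory in this picture. Those results start from a higher category of excitations, whose existence and properties are postulated. Doplicher and Roberts \cite{DR} obtain a compact group from the point charges of a quantum field theory. Here the only input is \eqref{axiom}, and the group is built from fluxes.

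The tools of \S\ref{convex} are due to \cite{SKK,HMS}, and the gluing of Markov states goes back to \cite{KFM}. We give proofs, in order to have statements which are exact on a lattice. Huang, McGreevy and Shi introduced immersed regions, the sectors of handlebodies, and `spiral maps' between sectors \cite{HMS}, and they studied remote detectability \cite{SHM}. In the plane, Kim and Ranard \cite{KR} derive string-net models from the axioms and a gappable boundary. To our knowledge, the existence of $G$, the quantisation in Thm.~\ref{thA}(b,c) and Thms.~\ref{thB} and \ref{thC} had not been derived from the axioms. Our use of invariants of tuples, varying functorially over free groups, is borrowed from the theory of pseudocharacters \cite{Laf}. Thm.~\ref{thC} uses property (T) for $\Aut(F_r)$ \cite{KKN}.

We do not treat states which satisfy \eqref{axiom} only approximately. Nor do we determine a Dijkgraaf--Witten twist, or claim that $G$ determines the phase.

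\subsubsection*{Structure of the paper}
In \S\ref{insights} we explain the idea of the construction in the case of gauge theory; the proofs do not depend on this section. Conventions and quoted results are in \S\ref{prelim}. In \S\ref{convex} we define $\Sigma(M)$ and establish transport, gluing and the algebra $\A(M)$. In \S\ref{group} we construct $G$ and prove Thm.~\ref{thA}. In \S\ref{motions} we prove Thms.~\ref{thB} and \ref{thC}.

\section{Insights from finite group gauge theory}\label{insights}

\pa
In gauge theory with group $G$, an observer confined to a handlebody of genus $k$ sees the holonomies $(g_1,\dots,g_k)$, up to simultaneous conjugation. For $k=1$ this is a conjugacy class. Classes cannot be multiplied, so the group is not directly visible.

The remedy is to carry along some reference fluxes. Fix the class $x$ of a tuple which generates $G$. The remaining gauge freedom is the centre of $G$, which acts trivially by conjugation. So the ways of extending $x$ over one more handle are the elements of $G$, and the ways of extending it over two more handles are the pairs of elements. A loop running through both handles measures the product.

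\pa
This recipe can be stated without mentioning $G$: choose $x$ with as many extensions as possible. To use it for a general liquid state, we need two facts. Firstly, what is measured along a graph must depend only on its homotopy class. This will follow by gluing in an immersed disc. Secondly, the number of extensions must be bounded. This will follow from entropy: a larger tuple is never lighter than a smaller one, while adding a handle multiplies the total weight by a constant.

\section{Preliminaries}\label{prelim}

\subsection{Conventions for quantum states}

A {\em channel} is a completely positive, trace preserving map. We use four standard results on finite dimensional systems.

\pa\label{ssa}
We have $S(X|YZ)\le S(X|Y)$ and $S(X|Y)+S(X|Z)\ge0$ \cite{LR}. Equality in the first is symmetric in $X$ and $Z$. It holds if, and only if, $\rho_{XYZ}$ is obtained from $\rho_{YZ}$ by a channel from $Y$ to $XY$. That channel can be chosen to depend only on $\rho_{XY}$ \cite{HJPW}.

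\pa\label{fixed}
Suppose that a channel on a Hilbert space $K$ fixes a state of full rank. Then $K=\bigoplus_iV_i\otimes W_i$, and there are full rank states $\tau_i$ on $W_i$, such that the fixed states are exactly those of the form $\bigoplus_i p_i\,\rho_i\otimes\tau_i$ \cite{BNPV}. This is the state space of $\bigoplus_i\mathrm{End}(V_i)$. Conjugations by unitaries of the $V_i$ form a subgroup of finite index in its group of affine automorphisms \cite{Kad}.

\pa\label{broadcast}
If a channel sends each state $\rho$ of a family to a bipartite state with both marginals equal to $\rho$, then the states of the family commute \cite{BCFJS}.

\pa\label{KL}
If all states supported in a subspace of $\mathcal H_X\otimes\mathcal H_Y$ have the same marginal on $X$, then each is determined by its marginal on $Y$ \cite{KL}.

\subsection{Conventions for regions and motions}

\pa
A {\em region} $(M,f)$ is a compact smooth 3-manifold with an immersion $f\colon M\to\R^3$. It is oriented by $f$ and has no closed component. Corners are always rounded. We write $M^+$ for $M$ with a thin outer collar added, over which $f$ has been extended. Boundary connected sum is denoted by $\natural$.

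At {\em scale} $\lambda$, the sites of $M^+$ are the points of $(\lambda f)^{-1}(\Lambda)$. Each carries its own copy of the Hilbert space of its image. Around each point near $M$, the map $\lambda f$ identifies a ball, of radius proportional to $\lambda$, with a Euclidean ball. In such a ball we can speak of neighbours, distances and marginals of $\sigma$. All statements about regions are made for sufficiently large $\lambda$. The bound on $\lambda$ will be uniform over compact families of regions.

\pa\label{SH}
Let $N$ be a compact 3-manifold with no closed component, and $W$ a 3-manifold without boundary. The derivative is a weak equivalence from the space of immersions $N\to W$ to the space of bundle maps $TN\to TW$ which are isomorphisms on fibres. This is the Smale--Hirsch theorem in codimension zero \cite{Phi}. Hence, up to homotopy, an immersion in $\R^3$ is a framing, and a regular homotopy is a path of framings. Recall that $\pi_1\SO(3)=\Z/2$, $\pi_2\SO(3)=0$ and $\pi_3\SO(3)=\Z$. A full twist of a 1-handle changes its framing by the generator of $\pi_1\SO(3)$.

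\pa\label{defmot}
A {\em motion} of $(M,f)$ is a diffeomorphism $\phi$ of $M$ together with a regular homotopy from $f$ to $f\circ\phi$. Homotopy classes of motions form a group $\Mot(M)$. By isotopy extension, the motion group of a link $L$ maps to $\Mot(M_L)$.

\subsection{Two sources of admissible partitions}

Given a unit vector $\nu$, call the neighbour $v+u_S$ of $v$ {\em lower} if $\langle\nu,u_S\rangle<-\frac1{10}$, and {\em upper} if $\langle\nu,u_S\rangle>\frac1{10}$.

\begin{Lemma}\label{admissible}
A partition $(B,D)$ of the neighbours of $v$ is admissible in each of the following cases.
\begin{enumerate}
\item[(i)] For some $\nu$, all lower neighbours are in $B$ and all upper neighbours are in $D$.
\item[(ii)] For a generic point $p$, one part consists of the neighbours which are closer to $p$ than $v$ is.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Put $\ell(S)=\langle\nu,u_S\rangle$ and $S_-=\{i:\langle\nu,u_i\rangle<0\}$. The numbers $\langle\nu,u_i\rangle$ have sum $0$, and their squares have sum $\frac43$. Hence $\ell(S_-)<-\frac12$. If $S$ is in $B$, then:
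$$\ell(S\cap S_-)+\ell(S\cup S_-)=\ell(S)+\ell(S_-)<-\tfrac25.$$
So one of $S\cap S_-$ and $S\cup S_-$ is a lower neighbour, and it connects $S$ to $S_-$ within $B$. The argument for $D$ is the same.

(ii) The two parts are the facets of the Voronoi cell which are visible from $p$, and those which are not. For any convex polytope both sets are connected or empty \cite{BM}.
\end{proof}

\section{The information convex set of a region}\label{convex}

\subsection{Adding and removing sites}

\begin{Definition}\label{defSigma}
Let $A$ be a set of sites of a region. Then $\Sigma(A)$ is the set of states $\rho$ on $A$ with the following property. For each site $v$ whose star meets $A$, there is a state on $A\cup\st(v)$ with marginals $\rho$ and $\sigma_{\st(v)}$. If $A$ is the set of all sites of $M$, we write $\Sigma(M)$.
\end{Definition}

This set is convex, and restriction to $A'\subset A$ maps $\Sigma(A)$ to $\Sigma(A')$. Call $v\in A$ {\em simple} if its neighbours in $A$ and its neighbours outside $A$ form an admissible partition $(B,D)$.

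\begin{Lemma}\label{simple}
Let $v\in A$ be simple. Let $\rho$ be a state on $A$ which extends over $\st(v)$ as in Def.~\ref{defSigma}. Then $S(v|A\setminus v)_\rho=S(v|B)_\sigma$. Moreover $\rho=\mathcal E(\rho_{A\setminus v})$, for a channel $\mathcal E$ from $B$ to $vB$ which does not depend on $\rho$.
\end{Lemma}
\begin{proof}
In the extended state, \pr{ssa} gives $-S(v|D)\le S(v|A\setminus v)\le S(v|B)$. The outer terms are equal by \eqref{axiom}. Now use the equality case of \pr{ssa}, noting that $\rho_{vB}=\sigma_{vB}$.
\end{proof}

\pa\label{round}
Let $b$ be the set of sites in a Euclidean ball with generic centre. Remove them in order of decreasing distance from the centre. By Lem.~\ref{admissible}(ii), each is simple when removed. Hence $\Sigma(b)=\{\sigma_b\}$. More generally, if $A$ contains neither sites of $b$ nor their neighbours, then each $\rho\in\Sigma(bA)$ equals $\sigma_b\otimes\rho_A$.

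\begin{Lemma}\label{add}
Let $A$ consist of all interior sites of a region $M$ and some sites on $\partial M$. Let $v\notin A$ be a site on $\partial M$. Then restriction $\Sigma(vA)\to\Sigma(A)$ is a bijection. Its inverse is a channel, and it changes entropy by a constant.
\end{Lemma}
\begin{proof}
Let $\nu$ be the outward normal at $v$, and put $h(x)=\langle\nu,x-v\rangle$. The geometric part of the argument takes place within a distance of $v$ which is independent of $\lambda$. There, $A$ contains all sites with $h<-\frac1{100}$ and none with $h>\frac1{100}$. So $A$ contains the lower neighbours of each of its sites, and $v$ is simple in $vA$. By Lem.~\ref{simple}, only surjectivity needs proof.

Take $R$ large, and generic points $p_1$ near $v+R\nu$ and $p_2$ near $v-10R\nu$. Let $A_i$ be the set of sites of $A$ within distance $|p_i-v|+5$ of $p_i$. Then $A_2$ contains $A_1$ and all its neighbours in $A$. As $R\to\infty$, the direction from a site of $A_1$ to $p_1$ tends uniformly to $\nu$. So does the direction from $p_2$ to a site of $A_2$ with $h\ge-2$. Let $\rho\in\Sigma(A)$.

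Firstly, remove the sites of $A_2$ from $A_2$ in order of decreasing distance from $p_2$. Each is simple when removed, by Lem.~\ref{admissible}(ii) if $h<-2$ and by Lem.~\ref{admissible}(i) otherwise. Thus $\Sigma(A_2)$ is a point, and $\rho_{A_2}=\sigma_{A_2}$.

Secondly, remove the sites of $A_1$ from $A$ in order of increasing distance from $p_1$. When a site is removed, its upper neighbours are absent and its lower neighbours are present, so it is simple. The same partitions occur if we start from $A_2$ in place of $A$. By Lem.~\ref{simple}:
$$S(A_1|A\setminus A_1)_\rho=S(A_1|A_2\setminus A_1)_\rho.$$
Hence $\rho=\mathcal R(\sigma_{A_2})$, for a channel $\mathcal R$ from $A_2\setminus A_1$ to $A\setminus A_1$.

Let $b$ be the set of sites at most three steps from $v$, so that $b\cap A\subset A_1$. Then $\mathcal R(\sigma_{A_2\cup b})$ is a state on $A\cup b$ with marginals $\rho$ and $\sigma_b$. Let $\rho'$ be its marginal on $vA$. It extends over each star contained in $b$. In particular $\rho'=\mathcal E(\rho)$, with $\mathcal E$ as in Lem.~\ref{simple}. Any other star is disjoint from $\st(v)$, and we extend $\rho'$ over it by applying $\mathcal E$ to an extension of $\rho$. So $\rho'\in\Sigma(vA)$.
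\end{proof}

\subsection{Transport}

\pa\label{shrink}
Say that $M$ {\em shrinks} to $M'\subset M$ if they are joined by a smooth isotopy through a decreasing family of regions. Sites then leave through the boundary, and we may remove them one at a time. By Lem.~\ref{add}, restriction $\Sigma(M)\to\Sigma(M')$ is a bijection, whose inverse is a channel, and which preserves differences of entropies.

In particular each $\rho\in\Sigma(M)$ has a unique extension $\rho^+\in\Sigma(M^+)$. So $\Sigma(M)$ is also the set of restrictions of those states on $M^+$ which agree locally with $\sigma$, as in \cite{SKK,HMS}. By \pr{round}, $\Sigma$ of a disjoint union of balls is a point.

\pa\label{transport}
Each immersion close to $f$ has the form $f\circ j$, where $j\colon M\to M^+$ is an embedding and $M^+$ shrinks to $j(M)$. Thus restriction identifies the convex sets of all nearby immersions with the single set $\Sigma(M^+,f)$. Two such identifications differ locally by a constant map, since near any given immersion both factor through restriction to a thinner enlargement of it. So over any compact family of immersions, for large $\lambda$, the sets $\Sigma(M,f)$ form a local system. The family $tf$, $1\le t\le2$, identifies the sets at all large scales, and we suppress $\lambda$ from now on.

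We call parallel translation in this local system {\em transport}. It depends only on the homotopy class of a regular homotopy. It is affine, preserves differences of entropies, and commutes with restriction to subregions. If a subregion of $M$ moves by an isotopy inside $M$, and $\rho\in\Sigma(M)$, then transport carries the marginal of $\rho$ on the initial position to its marginal on the final position.

A diffeomorphism $\phi$ identifies $(M,f\circ\phi)$ with $(M,f)$. Hence $\Mot(M)$ acts on $\Sigma(M)$.

\subsection{Gluing}

Let a properly embedded surface $F$, possibly disconnected, divide a region $M$ into two parts. Choose a neighbourhood $F\times[-2,2]$. Let $M_1$ be the part of $M$ below level $1$, let $M_2$ be the part above level $-1$, and put $M_0=M_1\cap M_2$.

\begin{Lemma}\label{glue}
Suppose that $\rho_1\in\Sigma(M_1)$ and $\rho_2\in\Sigma(M_2)$ have the same marginal $\rho_0$ on $M_0$. Then they are marginals of some $\rho\in\Sigma(M)$. The largest entropy of such a $\rho$ is $S(\rho_1)+S(\rho_2)-S(\rho_0)$.
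\end{Lemma}
\begin{proof}
Let $M_1'$ be the part below level $-\frac12$, and $M_2'$ the part above level $\frac12$. The shrinking of $M_1$ to $M_1'$ also shrinks $M_0$ to $M_0\cap M_1'$, with the same partition at each removed site. By Lem.~\ref{simple}, in the state $\rho_1$:
$$S(M_1\setminus M_1'\,|\,M_1')=S(M_1\setminus M_1'\,|\,M_0\cap M_1').$$
So $\rho_1=\mathcal R_1(\rho_0)$, for a channel $\mathcal R_1$ from $M_0\cap M_1'$ to $M_1'$. Likewise $\rho_2=\mathcal R_2(\rho_0)$. The two channels act on disjoint sets, and we put:
$$\rho=\mathcal R_1\mathcal R_2(\rho_0)=\mathcal R_1(\rho_2)=\mathcal R_2(\rho_1).$$
Tracing $M_2\setminus M_0$ out of $\mathcal R_1(\rho_2)$ gives $\rho_1$, and similarly the other marginal is $\rho_2$. Every star misses $M_1'$ or $M_2'$. If it misses $M_2'$, extend $\rho_1$ over it and apply $\mathcal R_2$; the other case is symmetric. Hence $\rho\in\Sigma(M)$. By \pr{ssa}, the stated entropy is an upper bound, and $\rho$ attains it.
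\end{proof}

\subsection{The algebra $\A(M)$ and the labels of a handlebody}

Let $K(M)$ be the span of the supports of the states in $\Sigma(M)$.

\begin{Lemma}\label{support}
Let $M'$ lie in the interior of $M$. Every state supported in $K(M)$ restricts to an element of $\Sigma(M')$.
\end{Lemma}
\begin{proof}
Take $\rho\in\Sigma(M)$ with support $K(M)$, and purify it by a system $E$. Let $b$ be a round ball, as in \pr{round}, containing a given star which meets $M'$. For $v\in b$, let $D_v$ and $B_v$ be its neighbours closer to and further from the centre. Remove $b$ from $M$ from the centre outwards. Then Lem.~\ref{admissible}(ii), Lem.~\ref{simple} and \eqref{axiom} give:
$$S(b|M\setminus b)_\rho=\sum_{v\in b}S(v|B_v)=-\sum_{v\in b}S(v|D_v)=-S(b).$$
Equivalently $S(bE)=S(b)+S(E)$, so the marginal on $bE$ is a product. Any state supported in $K(M)$ is obtained by conditioning on a measurement outcome on $E$. Its marginal on $b$ is therefore $\sigma_b$. This provides the extensions required in Def.~\ref{defSigma}.
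\end{proof}

\begin{Proposition}\label{structure}
We have $K(M)=\bigoplus_iV_i\otimes W_i$ and $\Sigma(M)=\{\bigoplus_ip_i\,\rho_i\otimes\tau_i\}$, as in \pr{fixed}. If $M\cong F\times[0,1]$ for a surface $F$, then each $V_i$ is one dimensional.
\end{Proposition}
\begin{proof}
Shrink $M$ to a region $M'$ in its interior. Restrict to $M'$, and then apply the channel of \pr{shrink}. By Lem.~\ref{support}, this sends all states on $K(M)$ into $\Sigma(M)$, and it fixes $\Sigma(M)$ pointwise. So \pr{fixed} applies.

The region $F\times[0,1]$ shrinks to each of $F\times[0,\frac13]$ and $F\times[\frac23,1]$. Restrict to these two disjoint pieces and extend each one back. By \pr{broadcast}, the states in $\Sigma(M)$ commute.
\end{proof}

\pa
We put $\A(M)=\bigoplus_i\mathrm{End}(V_i)$. A handlebody $N$ is a thickened surface. So $\Sigma(N)$ is a simplex, whose vertices $\rho_x$ have orthogonal supports. We call the indices $x$ {\em labels}, and write $X(N)$ for the finite set of labels.

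\begin{Lemma}\label{labels}
Let $N$ be a handlebody in the interior of a region $M$.
\begin{enumerate}
\item[(i)] There are orthogonal projections $E_x\in\A(M)$, $x\in X(N)$, such that each $\rho\in\Sigma(M)$ has marginal $\sum_x\rho(E_x)\,\rho_x$ on $N$. So if $M$ is a handlebody, restriction sends labels to labels.
\item[(ii)] If $\rho\in\Sigma(M)$ has marginal $\rho_x$ on $N$, then so does every state supported in the support of $\rho$.
\item[(iii)] A state in $\Sigma(N\sqcup N')$ with marginal $\rho_x$ on $N$ is a product state.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Let $e_x$ be the support projection of $\rho_x$. Shrink $N$ to two disjoint copies $N'$ and $N''$, and let $e_x',e_x''$ be the corresponding projections on these. The three projections agree on the support of every $\rho_y$. Hence $e_x\rho^+=e_x'\rho^+=e_x''\rho^+$ for each $\rho\in\Sigma(M)$.

Any star meeting $M$ lies in a round ball $b$ which is far from one of the copies, say $N'$. By \pr{round}, the marginal of $\rho^+$ on $bN'$ is a product. So $e_x\rho^+e_x=e_x'\rho^+e_x'$ has marginal proportional to $\sigma_b$ on $b$. Therefore $e_x\rho e_x$ is a multiple of an element of $\Sigma(M)$. Taking $\rho$ with support $K(M)$, we find that $e_xK(M)=\bigoplus_iV_i'\otimes W_i$, for subspaces $V_i'\subset V_i$. Let $E_x$ be the projection onto $\bigoplus_iV_i'$.

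(ii) By Lem.~\ref{support} the marginal lies in $\Sigma(N)$, and it is supported in the support of $\rho_x$.

(iii) Extend to $N^+\sqcup N'$ and condition on any measurement outcome on $N'$. By (ii), applied to $N\subset N^+$, the marginal on $N$ is still $\rho_x$.
\end{proof}

\section{Finite groups from liquid states}\label{group}

\subsection{Labels depend only on homotopy}

Let $(N,f_N)$ be a handlebody and $(M,f_M)$ any region. Consider pairs consisting of an immersion $j$ of $N$ in the interior of $M$ and a regular homotopy from $f_M\circ j$ to $f_N$. Since $M$ is framed, \pr{SH} shows that the space of such pairs is weakly equivalent to $\Map(N,M)$. By general position, each component contains a pair in which $j$ is an embedding. Such a pair gives a map $\Sigma(M)\to\Sigma(N)$: restrict, then transport.

\begin{Proposition}\label{homotopy}
This map depends only on the homotopy class of $j$.
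\end{Proposition}
\begin{proof}
By \pr{transport}, it suffices to prove the following. If $j_t\colon N\to M$ is a regular homotopy between embeddings, and $\rho\in\Sigma(M)$, then transport along $f_M\circ j_t$ carries the marginal of $\rho$ on $j_0(N)$ to its marginal on $j_1(N)$.

Shrink $N$ to a thin neighbourhood of a graph, and make $j_t$ generic. It becomes a sequence of isotopies and crossing changes. Isotopies are covered by \pr{transport}. In a crossing change, an arc $\alpha_0$ of the graph sweeps across an embedded disc $\Delta$ to an arc $\alpha_1$, and another strand pierces $\Delta$.

Let $N'\subset M$ be a neighbourhood of the embedded graph which contains both $\alpha_0$ and $\alpha_1$. Form $N''$ by attaching a thickening of $\Delta$ to $N'$, as an abstract 2-handle. The handle overlaps the piercing strand, so $N''$ is only immersed in $M$, but it is still a region. The thickened disc is an embedded ball in $M$. The marginals of $\rho$ on $N'$ and on this ball agree on the attaching collar. By Lem.~\ref{glue}, the marginal on $N'$ extends to a state in $\Sigma(N'')$. Inside $N''$ the crossing change is an isotopy, and \pr{transport} applies.
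\end{proof}

\pa\label{functor}
Let $F_k$ be the free group of rank $k$, and let $X_k$ be the set of labels of a handlebody with fundamental group $F_k$. By Prop.~\ref{homotopy} and Lem.~\ref{labels}(i), a homomorphism $F_k\to F_l$ gives a map $X_l\to X_k$. This is functorial, and conjugate homomorphisms give the same map. In particular $X_k$ does not depend on the chosen handlebody. The set $X_0$ is a point. Its image in $X_k$ is the {\em trivial label} $1$.

\begin{Lemma}\label{fill}
Let $M\natural T$ be a region, where $T$ is a solid torus. A state in $\Sigma(M\natural T)$ with trivial label on $T$ is determined by its marginal on $M$.
\end{Lemma}
\begin{proof}
Attach a 2-handle along a longitude of $T$. Changing the longitude by a meridian if necessary, we can arrange that the framing extends over the handle. So, after transport, the immersion extends. Both the given state and the state of the handle restrict to the trivial label on the attaching collar. By Lem.~\ref{glue}, the given state extends over the handle. The resulting region shrinks to $M$.
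\end{proof}

\subsection{Weights}

For $x\in X_k$, put $w(x)=\exp\big(S(\rho_x)-S(\rho_1)\big)$. Every isomorphism between fundamental groups of handlebodies is induced by an orientation preserving diffeomorphism. After twisting handles, this diffeomorphism also matches the framings up to homotopy. Since transport preserves differences of entropies, $w$ is well defined and invariant under $\Aut(F_k)$.

\begin{Lemma}\label{weights}
Write $F_{n+k+l}=F_n*F_k*F_l$. Suppose that $x_1\in X_{n+k}$ and $x_2\in X_{n+l}$ restrict to the same $x_0\in X_n$. Summing over the $y\in X_{n+k+l}$ which restrict to both $x_1$ and $x_2$, we have:
\begin{equation}\label{sum}
\sum_y w(y)=\frac{w(x_1)\,w(x_2)}{w(x_0)}.
\end{equation}
In particular such a $y$ exists.
\end{Lemma}
\begin{proof}
Take a thickened surface with fundamental group $F_n$. Attach $k$ handles to one side and $l$ to the other. The states with marginals $\rho_{x_1}$ and $\rho_{x_2}$ are the mixtures of the $\rho_y$. These have orthogonal supports, so the largest entropy of a mixture is $\log\sum_ye^{S(\rho_y)}$. By Lem.~\ref{glue}:
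$$\sum_ye^{S(\rho_y)}=e^{S(\rho_{x_1})+S(\rho_{x_2})-S(\rho_{x_0})}.$$
When $x_1$ and $x_2$ are trivial, Lem.~\ref{fill} shows that the only term is $y=1$. Divide by the equation for that case.
\end{proof}

\begin{Lemma}\label{bound}
Put $d=\sum_{c\in X_1}w(c)$. For all $n$, each fibre of $X_{n+1}\to X_n$ has at most $d$ elements.
\end{Lemma}
\begin{proof}
Let $y\in X_{n+1}$ lie over $x\in X_n$. Write $F_{n+2}=F_n*\langle s,t\rangle$. Let $y'\in X_{n+2}$ be the pullback of $y$ along the homomorphism which identifies $t$ with $s$. It restricts to $y$ on $F_n*\langle s\rangle$, and to $1$ on the complementary free factor $\langle s^{-1}t\rangle$. By Lem.~\ref{fill}, it is the only label which does so. Hence \eqref{sum} gives $w(y')=w(y)$.

On the other hand, $y'$ restricts to $y$ on both $F_n*\langle s\rangle$ and $F_n*\langle t\rangle$. So \eqref{sum} also gives:
\begin{equation}\label{ineq}
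w(y)=w(y')\le w(y)^2/w(x).
\end{equation}
Thus $w(y)\ge w(x)$. Finally, apply \eqref{sum} to $x$ and $c\in X_1$, over the trivial group, and sum over $c$. The total weight of the fibre over $x$ is $d\,w(x)$.
\end{proof}

\subsection{The group $G$}

\begin{Proposition}\label{reconstruct}
There is a finite group $G$, with bijections $X_k\cong\Hom(F_k,G)/G$ which are natural in $F_k$, such that $w(P)=|P|$.
\end{Proposition}
\begin{proof}
By Lem.~\ref{bound}, we can choose $n$ and $x\in X_n$ so that the fibre of $X_{n+1}\to X_n$ over $x$ is as large as possible. Call this fibre $G$. Let $X_k^x\subset X_{n+k}$ be the set of labels which restrict to $x$ on $F_n$. This is a contravariant functor of $F_k$.

{\em The group law.} Restriction to the $k$ generators gives a map $X_k^x\to G^k$. By Lem.~\ref{weights}, each fibre of $X_{k+1}^x\to X_k^x$ maps onto $G$. By maximality it maps bijectively. By induction, $X_k^x\to G^k$ is a bijection. The word $st\in F_2$ now defines a multiplication $G^2\to G$. The empty word defines a unit, and $s^{-1}$ defines an inverse. The group axioms are identities between words, so they hold by functoriality. For the same reason, $X_k^x=\Hom(F_k,G)$ as a functor.

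Forgetting $x$ gives natural maps $q\colon G^k\to X_k$. They are onto by Lem.~\ref{weights}.

{\em The weights.} For $y\in G$, the label $y'$ is now the only one which restricts to $y$ on both $F_n*\langle s\rangle$ and $F_n*\langle t\rangle$. So \eqref{ineq} is an equality, and $w(y)=w(x)$. By \eqref{sum} and induction on $k$, every element of $X_k^x$ has weight $w(x)$. Applying \eqref{sum} to $x$ and $P\in X_k$, over the trivial group, gives $w(P)=|q^{-1}(P)|$.

{\em The fibres of $q$.} Let $g\in G^k$ and $t\in G$. The labels $q(g)$ and $q(tgt^{-1})$ are pullbacks of $q(g,t)$ along conjugate homomorphisms $F_k\to F_{k+1}$. So they are equal.

Conversely, suppose that $q(g)=q(g')$. Let $F$ be a surface with fundamental group $F_k$. Form a handlebody $M$ by attaching a handlebody of genus $n$ to $F\times[0,3]$ along two discs, one at each end. Then $\pi_1M=F_n*F_k*\langle t\rangle$. Immerse $M$ in $\R^3$, and divide it along $F\times\{1,2\}$ as in Lem.~\ref{glue}. The middle piece $M_2$ is a thickening of $F$. The other piece $M_1$ is a handlebody with group $F_n*F_k*F_k$, whose last two factors map to $F_k$ and to $tF_kt^{-1}$.

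Give $M_1$ the label $(g,g')\in X_{2k}^x$, and give $M_2$ the label $q(g)$. By Lem.~\ref{labels}(iii), both states have marginal $\rho_{q(g)}\otimes\rho_{q(g)}$ on $M_0$. So they glue. Any label which occurs in the glued state lies in $X_{k+1}^x$ and restricts to $(g,g')$ on $M_1$. It is therefore a pair $(g,t)$ with $g'=tgt^{-1}$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thA}]
Part (b) is Prop.~\ref{reconstruct}.

(a) Choose a surjection $\psi\colon F_k\to\pi_1M$. Prop.~\ref{homotopy} and Lem.~\ref{labels}(i) give projections $E_P$, for $P\in\Hom(F_k,G)/G$. If $r\in\ker\psi$, then the composite $\langle r\rangle\to F_k\to\pi_1M$ factors through $F_0$. Hence $E_P=0$ unless $P(r)=1$. So only classes $P\in\Fl(M)$ occur.

Any homomorphism $F_l\to\pi_1M$ lifts through $\psi$. So the distribution which it defines on $X_l$ is pushed forward from $\Fl(M)$. This proves independence of $\psi$ and compatibility with restriction. Compatibility with transport holds by construction.

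To see that $E_P\ne0$, write $M$ as a handlebody with 2-handles attached, and give the handlebody the label $P$. The attaching collars have trivial labels, so the state extends to $M$ by Lem.~\ref{glue}.

(c) Each of $T_0,T_1,T_2$ has a single state. By Lem.~\ref{glue}, the largest entropy in $\Sigma(T)$ is $S(T_1)+S(T_2)-S(T_0)$. By (b), it is also $S(\rho_1)+\log\sum_P|P|=S(\rho_1)+\log|G|$. Since $T$ lies in a ball, $\rho_1=\sigma_T$.

Finally, suppose that $G'$ also satisfies (a) and (b). Then $X_k\cong\Hom(F_k,G')/G'$ naturally. The fibre of $X_{n+1}$ over the class of a tuple is the quotient of $G'$ by the centraliser of that tuple. It is largest exactly when this centraliser is the centre. So the construction in Prop.~\ref{reconstruct} returns $G'$.
\end{proof}

\begin{Remark}[$G$ is an invariant of the phase]
Let two liquid states $\sigma,\sigma'$ be related by a circuit of finite depth and range. Apply its gates to a state in $\Sigma(M^+)$, and restrict to $M$. By \pr{round}, the result lies in the convex set of $M$ for $\sigma'$. This map commutes with restriction and transport, and the inverse circuit inverts it. So the two states have isomorphic functors $X_k$, and hence isomorphic groups.
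\end{Remark}

\section{Motion group and loop braid group representations}\label{motions}

\subsection{Flux determines the state}

For $P\in\Fl(M)$, let $\Sigma_P(M)$ be the set of states with $\rho(E_P)=1$. If $\partial M$ is connected, call $P$ {\em anchored} when it maps $\pi_1(\partial M)$ onto $G$.

\begin{Proposition}\label{determine}
If $P$ is anchored, then restriction from $\Sigma_P(M)$ to a collar $\partial M\times[0,1]$ is injective.
\end{Proposition}
\begin{proof}
Choose a Heegaard splitting $M=C\cup N$. Here $C$ is the collar with 1-handles attached on its inner side, and $N$ is a handlebody in the interior of $M$. All states in $\Sigma_P(M)$ have the same label on $N$. Apply Lem.~\ref{labels}(ii) to one with maximal support, and then apply \pr{KL}. We find that a state in $\Sigma_P(M)$ is determined by its marginal on $C$.

Write $C=(\partial M\times[0,1])\natural T_1\natural\cdots\natural T_m$, where the $T_i$ are solid tori. Sliding one foot of a handle around a loop in the inner surface of the collar multiplies the flux of the handle by the flux of that loop. Since $P$ is anchored, we can choose the decomposition so that every $T_i$ has trivial flux. Now apply Lem.~\ref{fill} $m$ times.
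\end{proof}

\subsection{Motions of arbitrary links}

\pa\label{extend}
Let a region $M'$ be obtained from $M$ by adding disjoint regions and attaching 1-handles and 2-handles. Then every motion of $M$ whose diffeomorphism is the identity near $\partial M$ extends, up to homotopy, to a motion of $M'$.

Indeed, extend the diffeomorphism by the identity. By \pr{SH}, we must extend a path of framings with prescribed ends. On the new components we take the constant path. Over a 2-handle the obstruction lies in $\pi_2\SO(3)=0$. Over a 1-handle it lies in $\pi_1\SO(3)$, and we remove it by twisting that handle. (In both applications below the 1-handles are attached last.) Restriction $\Sigma(M')\to\Sigma(M)$ intertwines the two motions.

\begin{Proposition}\label{virtab}
Let $M$ be a connected region. The motions whose diffeomorphism is the identity near $\partial M$ act on $\Sigma(M)$ through a virtually abelian group.
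\end{Proposition}
\begin{proof}
Take a handlebody $N$ with a label whose entries generate $G$. Form a region $M'$ by joining $N$ to each component of $\partial M$ with one 1-handle. Then $\partial M'$ is connected. Let $\Sigma'\subset\Sigma(M')$ be the set of states whose flux is anchored with probability one. It is invariant under $\Mot(M')$. By Lem.~\ref{glue}, each state in $\Sigma(M)$ can be glued to the chosen label on $N$. So $\Sigma'\to\Sigma(M)$ is onto. By \pr{extend}, it suffices to show that $\Mot(M')$ acts on $\Sigma'$ through a virtually abelian group.

The set $\Fl(M')$ is finite, and the convex set of the boundary collar is a simplex by Prop.~\ref{structure}. So a subgroup $H$ of finite index in $\Mot(M')$ acts trivially on both. By \pr{fixed}, we may also assume that each element of $H$ acts on $\Sigma(M')$ by unitaries $U_i$ on the $V_i$.

By Prop.~\ref{determine}, $H$ fixes $\Sigma_P(M')$ pointwise whenever $P$ is anchored. So each $U_i$ is a scalar on $E_PV_i$. The states in $\Sigma'$ are supported on the sum of these subspaces. Hence $H$ acts on $\Sigma'$ through an abelian group.
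\end{proof}

\begin{proof}[Proof of Thm.~\ref{thB}]
The statement about fluxes follows from Thm.~\ref{thA}(a). The motions which preserve each component of $L$ with its orientation form a subgroup of finite index. They preserve the meridian and the longitude of each boundary torus of $M_L$. So their diffeomorphisms can be taken to be the identity near $\partial M_L$, and Prop.~\ref{virtab} applies.
\end{proof}

\subsection{The loop braid group}

Let $Y_r$ be the connected sum of $r$ copies of $S^1\times S^2$, with an open ball removed. We use two published results. The map $\pi_0\mathrm{Diff}^+(Y_r)\to\Aut(F_r)$ is onto and has finite kernel \cite{Lau}. For $r\ge6$, the group $\Aut(F_r)$ has property (T) \cite{KKN}; so none of its finite index subgroups maps non-trivially to $\Z$.

\begin{Lemma}\label{finite}
Let $r\ge6$, and give $Y_r$ any immersion in $\R^3$. Then $\Mot(Y_r)$ acts on $\Sigma(Y_r)$ through a finite group.
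\end{Lemma}
\begin{proof}
The boundary is a sphere, so every motion can be taken to be the identity near it. By Prop.~\ref{virtab}, the image is virtually abelian.

The space $Y_r$ is homotopy equivalent to a wedge of $r$ circles and $r$ 2-spheres. By \pr{SH}, it has finitely many regular homotopy classes of immersions, and there is an exact sequence:
$$\pi_1\Map(Y_r,\SO(3))\longrightarrow\Mot(Y_r)\longrightarrow\pi_0\mathrm{Diff}^+(Y_r).$$
The image of the second map has finite index. Modulo torsion, the first group is $H^2(Y_r;\Z)\cong H_1(Y_r;\Z)=\Z^r$, with its natural action of $\Aut(F_r)$. In particular $\Mot(Y_r)$ is finitely generated.

Consider a homomorphism to $\Z$ from a finite index subgroup of $\Mot(Y_r)$. A finite index subgroup of $\mathrm{GL}_r(\Z)$ fixes no non-zero linear form on $\mathbb Q^r$. So the homomorphism vanishes on the elements coming from the first group. It therefore factors through a finite index subgroup of $\Aut(F_r)$, and is zero. Hence every virtually abelian quotient of $\Mot(Y_r)$ is finite.
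\end{proof}

\begin{proof}[Proof of Thm.~\ref{thC}]
Attach a 2-handle to $M_L$ along the longitude of each component of $L$. The result is the connected sum of $n$ copies of $S^1\times S^2$, with $n+1$ balls removed. Add a disjoint copy of $Y_6$, and join all the boundary spheres into one with $n+1$ 1-handles. This gives $Y=Y_{2n+6}$.

Each longitude bounds a disc in $M_L$. This has two consequences. Firstly, the framing of $M_L$ extends over the 2-handles, and hence over $Y$. So after transport we may regard $M_L$ as a subregion of a region $Y$. Secondly, the longitudes have trivial flux in every state. So, by Lem.~\ref{glue}, the restriction $\Sigma(Y)\to\Sigma(M_L)$ is onto.

By \pr{extend}, each pure loop braid extends to a motion of $Y$. By Lem.~\ref{finite}, the pure loop braids therefore induce only finitely many maps of $\Sigma(M_L)$. They form a subgroup of index $n!$ in $\LB_n$.
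\end{proof}

\end{document}
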